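# Automorphisms of $\mathrm{SL}_n$ character varieties of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every even $n\ge 4$ we determine the algebraic automorphism group of the $\mathrm{SL}_n(\mathbb C)$ character variety of a closed surface of genus at least two. It is generated by mapping classes, central characters and duality. We also determine all isomorphisms between the corresponding twisted character varieties. For every $n\ge3$ we obtain the same classification for automorphisms that preserve the $\mathrm{SU}(n)$ locus.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and fix $p\in\Sigma$. The group $\pi=\pi_1(\Sigma\setminus p)$ is free on standard generators $a_1,b_1,\dots,a_g,b_g$. The loop around $p$ is $r=\prod[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$. For $G=\mathrm{SL}_n(\mathbb C)$ and $\zeta\in\mu_n$, put
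$$R_\zeta=\{\rho:\pi\to G\mid \rho(r)=\zeta I\},\qquad X_\zeta=R_\zeta/\!\!/G .$$
Thus $X_1$ is the character variety of $\Sigma$. For $\zeta$ primitive, $X_\zeta$ is the smooth twisted character variety.

Call an isomorphism $X_\zeta\to X_{\zeta'}$ **standard** if it is a composition of the following:

- multiplication by a character $\chi:\pi\to\mu_n$;
- duality, $\rho\mapsto(\rho^\top)^{-1}$;
- the action of a homeomorphism of $(\Sigma,p)$.

Duality and orientation-reversing homeomorphisms replace $\zeta$ by $\zeta^{-1}$. The algebraic rigidity problem, an instance of Ivanov's metaconjecture, asks whether every automorphism is standard.

**Previous results.** Marché and Simon [MS] answered this positively for $n=2$ and $\zeta=1$. Kim [K] extended their theorem to relative automorphisms of $\mathrm{SL}_2$ character varieties of punctured surfaces. The one-holed torus and four-holed sphere had been treated in [E, CL]. All of these results concern $\mathrm{SL}_2$. To my knowledge, $\operatorname{Aut}(X_\zeta)$ was not known, even up to finite index, for any $n\ge3$ and $g\ge2$.

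**Theorem A.** *Let $n\ge4$ be even and $\zeta,\zeta'\in\mu_n$. Every isomorphism of complex varieties $X_\zeta\to X_{\zeta'}$ is standard.*

**Theorem B.** *Let $n\ge3$. Every automorphism of $X_1$ that maps the locus of $\mathrm{SU}(n)$ characters into itself is standard.*

**Corollary C.** *Let $n\geq 4$ be even.*

1. *With $\operatorname{Mod}^\pm(\Sigma)$ the extended mapping class group,*
$$\operatorname{Aut}(X_1)\cong H^1(\Sigma,\mu_n)\rtimes\big(\operatorname{Mod}^\pm(\Sigma)\times\mathbb Z/2\big).$$
2. *$X_\zeta\cong X_{\zeta'}$ if and only if $\zeta'=\zeta^{\pm1}$.*

*For odd $n\ge3$, the group in (1) is the stabilizer of the $\mathrm{SU}(n)$ locus in $\operatorname{Aut}(X_1)$.*

Part (2) gives non-isomorphic smooth Galois conjugate character varieties in every genus $g\ge2$, for example when $n=8$. For the related question about homotopy types, see Shen and Zhang [SZ]. For odd $n$, I do not prove that every automorphism preserves the unitary locus.

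**Method.** The key idea of [MS, K] is that an automorphism transports valuations at infinity. A valuation gives an action on a tree, and hence curves on $\Sigma$. The functions that remain bounded then recover the curve complex.

For $n\ge3$ the tree becomes a higher-dimensional building, and this argument breaks down. We restore the tree by using points of $X_\zeta$ over non-closed fields, at which the representation takes values in a *rank-one form* of $\mathrm{SL}_n$. The form is either $\mathrm{SL}_2(D)$, for a division algebra $D$ of degree $n/2$, or $\mathrm{SU}(n-1,1)$. It is detected by a Brauer class or by a real component, so a finite-index group of automorphisms preserves it. The multicurve basis used in [MS, K] is replaced by the weights of Goldman's twist tori.

## 2. Conventions and quoted results

Throughout, $n\ge3$. We often write $R,X$ for $R_\zeta,X_\zeta$, and $\operatorname{tr}_\beta$ for the trace function of $\beta\in\pi$.

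We view $\rho$ as a flat bundle on $\Sigma\setminus p$. Its adjoint bundle $\operatorname{ad}\rho$ extends over $p$. A *curve* is an essential simple closed curve, taken up to isotopy in $\Sigma$ and represented away from $p$. Moving a loop across $p$ only multiplies its holonomy by $\zeta^{\pm1}$. "General" means in a suitable dense open set.

**Fact 1.** *$R$ is irreducible, and restriction to any $g-1$ of the pairs $(a_i,b_i)$ maps $R$ onto $G^{2g-2}$.*

Surjectivity is Shoda's theorem that every element of $G$ is a commutator. Every component of $R$ has dimension at least $(2g-1)\dim G$. By [LS], the sum of $\chi(1)^{-2}$ over the nontrivial irreducible characters of $\mathrm{SL}_n(\mathbb F_q)$ tends to $0$ as $q\to\infty$. Frobenius' formula therefore gives $|R(\mathbb F_q)|\sim|\mathrm{SL}_n(\mathbb F_q)|^{2g-1}$ for $q\equiv1 \pmod n$. The Lang–Weil estimate gives irreducibility.

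**Fact 2** ([G1], [P]). *If $\rho$ has scalar centralizer, the scheme $R$ is smooth at $\rho$, with tangent space $Z^1(\pi_1\Sigma,\operatorname{ad}\rho)$. The locus $X^{\rm irr}$ of irreducible characters is smooth. It carries an Azumaya algebra $\mathcal A$ of degree $n$ and a tautological homomorphism $\pi\to \mathrm{SL}_1(\mathcal A)$. At a point over a field $L\supset\mathbb C$, the fibre of $\mathcal A$ is the $L$-algebra spanned by the corresponding representation.*

The complement of $X^{\rm irr}$ has codimension at least two. Indeed, sums of $k\ge2$ irreducibles of ranks $n_i$ have codimension $(2g-2)\sum_{i\ne j}n_in_j-2(k-1)\ge2$.

**Fact 3.** *Let $F$ be a field of characteristic zero, let $L=F((t))$, and let $\mathbf H$ be an $L$-form of $\mathrm{SL}_n$ of $L$-rank at most one. Let $\rho:\pi\to\mathbf H(L)$ have $\rho(r)$ central. Then there is a pants decomposition $Q$ such that, for every loop $\beta$ in a pair of pants of $Q$, the eigenvalues of $\rho(\beta)$ are integral over $F[[t]]$.*

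By [BT], $\mathbf H(L)$ acts on a tree or a point, with bounded vertex stabilizers and with the centre acting trivially. So $\pi_1\Sigma$ acts on it. Stallings' construction (see [CS]) pulls back the midpoints of edges to a multicurve whose complementary components have fundamental groups fixing vertices. Extend this multicurve to $Q$. Elements of bounded subgroups have integral eigenvalues.

Let $M$ be $\operatorname{Mod}^\pm(\Sigma)$ modulo its centre. The centre is trivial for $g\geq3$ and is generated by the hyperelliptic involution for $g=2$.

**Fact 4** ([I], [Ko], [L]). *$M$ is the automorphism group of the curve complex. Every isomorphism between finite-index subgroups of $M$ is conjugation by an element of $M$.*

For $g=2$ this uses the identification of $M$ with the extended mapping class group of the six-punctured sphere.

## 3. Twist tori

A matrix is *regular* if it has a cyclic vector.

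**Lemma 1.** *Let $f_1,f_2,f_3$ be characteristic polynomials of elements of $\mathrm{SL}_d(k)$, split over the field $k$. Suppose $f_1$ has distinct roots. Then there are $Y_1,Y_2\in \mathrm{SL}_d(k)$, with scalar common centralizer, such that $Y_1,Y_2,Y_2Y_1$ are regular with characteristic polynomials $f_1,f_2,f_3$.*

*Proof.* Let $Y_2$ be lower bidiagonal, with the roots of $f_2$ on the diagonal and ones below it. Let $\lambda_i$ be the roots of $f_1$, and let $Y_1$ have columns $\lambda_1e_1,\dots,\lambda_{d-1}e_{d-1},v$.

The vector $e_1$ is cyclic for $Y_2Y_1$. In the resulting basis, $Y_2Y_1$ is a companion matrix whose last column can be prescribed by choosing $v$. Choose $v$ to obtain $f_3$. Determinants then force $v_d=\lambda_d$.

A matrix commuting with $Y_1$ and $Y_2$ is a polynomial in each, so it is both upper and lower triangular. A diagonal matrix commuting with $Y_2$ is scalar. ∎

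For a pants decomposition $P$, let $X^P\subset X^{\rm irr}$ be the open set where $\rho$ is irreducible on each pair of pants and each $\rho(\gamma)$, $\gamma\in P$, has distinct eigenvalues. Ordering these eigenvalues defines an étale $S_n^P$-cover $\widetilde X^P\to X^P$.

**Lemma 2.** *The map $c_P:R\to(\mathbb C^{n-1})^P$ recording the characteristic polynomials along $P$ is dominant. The set $X^P$ is nonempty, and $\widetilde X^P$ is irreducible.*

*Proof.* Fix $\gamma_0\in P$. Prescribe the eigenvalues $1,\dots,1$ on $\gamma_0$, and distinct eigenvalues on each other curve. Every pair of pants has a boundary curve other than $\gamma_0$. So Lemma 1 realizes these data on each pair of pants, with regular boundary holonomies and scalar centralizer. In the pants containing $p$, absorb $\zeta$ into $f_3$. Regular matrices with the same characteristic polynomial are conjugate, so the pieces glue to a smooth point $\rho\in R$.

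The map $H^1(\Sigma,\operatorname{ad}\rho)\to\bigoplus_{\gamma\in P}H^1(\gamma,\operatorname{ad}\rho)$ is onto. Indeed, its cokernel embeds in the following sum over the pants $S$:
$$\bigoplus_S H^2(S,\partial S;\operatorname{ad}\rho)=\bigoplus_S H^0(S,\operatorname{ad}\rho)^*=0 .$$
For regular $\rho(\gamma)$, the differential of the characteristic polynomial identifies $H^1(\gamma,\operatorname{ad}\rho)$ with $\mathbb C^{n-1}$. Thus $c_P$ is a submersion at $\rho$, and hence is dominant.

A proper invariant subspace on a pair of pants forces a multiplicative relation among the boundary eigenvalues. The relation is nontrivial, because some curve of $P$ occurs exactly once in that boundary. Hence $X^P\ne\emptyset$.

Since $c_P$ is a submersion at $\rho$, loops near $\rho$ permute the eigenvalues of $\gamma_0$ arbitrarily and fix the others. As $\gamma_0$ was arbitrary, the monodromy group is $S_n^P$. ∎

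Let $T\subset G$ be the diagonal torus. Given a co-oriented curve $\gamma$ with distinct ordered eigenvalues, cut the flat bundle along $\gamma$ and reglue by $z\in T$, acting in the eigenbasis. This is Goldman's twist [G2]. We write $z\cdot x$ for the result and $T_\gamma\cdot x\subset X$ for the orbit. The orbit is unchanged when $\gamma$ moves across $p$, since $z$ extends flatly over the annulus swept out. Twisting along all curves of $P$ gives an algebraic action of $T^P$ on $\widetilde X^P$.

**Lemma 3.** *Let $x\in X^P$. The points of $X$ having the same traces as $x$ on all loops in the pants of $P$ form the set $T^P\cdot x$. The orbit map identifies this closed subvariety with the quotient of $T^P$ by a finite subgroup.*

*Proof.* By irreducibility, equal traces give determinant-one isomorphisms over the pants. Along each curve, the two adjacent isomorphisms differ by an element of $T$. This proves the first claim.

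An isomorphism between two twists of $x$ is scalar on each pair of pants. So the twist parameters differ by scalars, and the isomorphism respects the orderings. Thus the lifts of $x$ to $\widetilde X^P$ have finite stabilizers and pairwise disjoint orbits. These orbits are the components of the preimage of $T^P\cdot x$, and each maps isomorphically onto it. ∎

Let $\mathfrak a_\gamma(x)\subset T_xX$ be the $\mathbb Q$-span of the velocities of the twists along $\gamma$ by cocharacters of $T$. These spaces form a $\mathbb Q$-local system on a dense Zariski open set. Lemmas 2 and 3 give:

$(*)$ *The sum $\mathfrak a_P=\bigoplus_{\gamma\in P}\mathfrak a_\gamma$ is direct. Its summands are irreducible and pairwise non-isomorphic on every dense Zariski open subset of $X^P$.*

A morphism of tori that preserves the origin is a homomorphism. Hence the following are equivalent for an isomorphism $\varphi:X_\zeta\to X_{\zeta'}$:

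- $\varphi$ maps general $T_\gamma$-orbits onto $T_\delta$-orbits;
- $d\varphi$ maps $\mathfrak a_\gamma$ onto $\mathfrak a_\delta$ at general points;
- $d\varphi$ maps the complex span of $\mathfrak a_\gamma$ onto that of $\mathfrak a_\delta$ at general points.

We then write $\varphi_*\mathfrak a_\gamma=\mathfrak a_\delta$.

**Lemma 4.** *If $\mathfrak a_\gamma=\mathfrak a_\delta$, then $\gamma=\delta$.*

*Proof.* For disjoint curves this follows from $(*)$. Suppose $i(\gamma,\delta)>0$. Since $\mathfrak a_\delta$ annihilates $\operatorname{tr}_\delta$, it suffices to show that $\mathfrak a_\gamma$ does not.

Choose $P\ni\gamma$ and put $\delta$ in minimal position with $P$. Then
$$\operatorname{tr}_\delta(z\cdot x)=\operatorname{tr}\big(z_{\gamma_1}^{\pm1}N_1\cdots z_{\gamma_k}^{\pm1}N_k\big),$$
where the $N_j$ are the holonomies along the arcs of $\delta$, written in eigenbases. Choose the index $1$ at every positive crossing and the index $n$ at every negative crossing. The resulting character of $T^P$ arises from no other choice of indices, and it is nontrivial on $T_\gamma$. Its coefficient is a product of entries of the $N_j$. As $\widetilde X^P$ is irreducible, it suffices to show that no entry vanishes identically.

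If an arc joins different curves, monodromy permutes the entries transitively. So none vanishes identically.

Otherwise both ends lie on one curve $\gamma'$, and monodromy is transitive on the diagonal entries and on the off-diagonal entries. Close the arc along $\gamma'$ to an essential simple loop $\beta$. The group $\langle\beta,\gamma'\rangle$ contains the group of the pants through which the arc passes. If all off-diagonal entries vanished, that group would act reducibly. If all diagonal entries vanished, then $\operatorname{tr}_\beta\equiv0$. Both contradict Lemma 2. ∎

Let $\mathrm{Std}_\zeta$ be the group of standard automorphisms of $X_\zeta$. Characters and duality preserve each $\mathfrak a_\gamma$, while a homeomorphism $h$ sends $\mathfrak a_\gamma$ to $\mathfrak a_{h\gamma}$. By Lemma 4 this defines a surjection
$$\mathrm{Std}_\zeta\to M .$$
Its kernel is finite, because a homeomorphism isotopic to the identity in $\Sigma$ acts as multiplication by a character.

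## 4. Rank-one forms and trees

We treat two cases together.

- **Case A:** $n=2m$, and $\Gamma=\operatorname{Aut}(X_\zeta)$.
- **Case B:** $\zeta=1$, and $\Gamma$ is the group of automorphisms commuting with the real structure $\sigma[\rho]=[(\bar\rho^\top)^{-1}]$.

In both cases $\mathrm{Std}_\zeta\subset\Gamma$, and $\Gamma$ preserves the smooth locus $X^{\rm sm}$. We define a finite-index subgroup $\Gamma_0\subset\Gamma$.

In Case A, purity for the Brauer group [Gr, §6] extends $[\mathcal A]$ uniquely across codimension two to a class $\alpha\in\operatorname{Br}(X^{\rm sm})[n]$. This group is finite, being a quotient of $H^2(X^{\rm sm},\mu_n)$. Let $\Gamma_0$ be the stabilizer of $\alpha$. (For an earlier use of this Brauer class, on $\mathrm{SL}_2$ character curves of knots, see [CRS].)

In Case B, let $\Gamma_0$ be the subgroup preserving each of the finitely many components of $X^{\rm sm}(\mathbb R)$. An irreducible real character has an invariant Hermitian form, unique up to a real scalar. Its unordered signature is locally constant. Removing a subset of codimension two does not disconnect a manifold, so $\Gamma_0$ preserves this signature wherever it is defined.

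We next choose a complete valued field $F$ and an $F$-form $\mathbf H$ of $\mathrm{SL}_n$.

In Case A, let $F=\mathbb C((s_1))((s_2))$ and let $\omega$ be a primitive $m$-th root of unity. Let $D$ be the $F$-algebra generated by $u,v$ with
$$u^m=s_1,\qquad v^m=s_2,\qquad vuv^{-1}=\omega u .$$
It is a skew field of iterated Laurent series, central of degree $m$ over $F$. Put $\mathbf H=\mathrm{SL}_2(D)$, the group of elements of reduced norm one in $M_2(D)$. Call $Y\in\mathbf H(F)$ *hyperbolic* if its reduced characteristic polynomial is a product of two coprime monic polynomials of degree $m$ over $F$.

In Case B, let $F=\mathbb R$ and $\mathbf H=\mathrm{SU}(n-1,1)$. Call $Y$ *hyperbolic* if it has an eigenvalue of modulus greater than one.

Hyperbolicity is an open condition, by Hensel's lemma in Case A. A hyperbolic element commutes with a nontrivial $F$-cocharacter of $\mathbf H$:

- In Case A, the factorization gives an idempotent $e\in F[Y]$ of reduced rank $m$. Take $te+t^{-1}(1-e)$.
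- In Case B, act by $t$ and $t^{-1}$ on the two isotropic eigenlines, and trivially on their orthogonal complement.

**Lemma 5.** *Suppose $P$ contains a separating curve. There is $\rho:\pi\to\mathbf H(F)$ with $\rho(r)=\zeta$ and scalar centralizer, such that $\rho(\gamma)$ is hyperbolic for all $\gamma\in P$.*

*Proof. Case A.* Let the separating curve cut $\Sigma$ into $\Sigma_1$ and $\Sigma_2$, with $p$ in its collar. Put $E=F(u)$.

Use Lemma 1 with $d=2$ to construct $\mathrm{SL}_2(E)$ local systems on both sides, with eigenvalues $2^{\pm1}$ on the interior curves of $P$. The gluing can be done in $\mathrm{SL}_2(E)$, since all boundary holonomies are diagonalizable over $E$. Choose the outer boundary holonomies to be
$$\operatorname{diag}(u,u^{-1})\ \text{ on }\Sigma_1,\qquad \operatorname{diag}(\zeta u^{-1},\zeta^{-1}u)\ \text{ on }\Sigma_2 .$$
Choose $k$ with $\omega^k=\zeta^2$, and conjugate the second local system by $\operatorname{diag}(1,v^k)$. Its boundary holonomy becomes $\operatorname{diag}(\zeta u^{-1},\zeta u)$. The product of the two boundary holonomies is now $\zeta$, so the two sides glue.

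Finally, choose a nonseparating $\gamma\in P$ in $\Sigma_1$. Take an $E$-basis in which its holonomy is $\operatorname{diag}(2,1/2)$, and twist along it by $\operatorname{diag}(v,v^{-1})$.

All holonomies along $P$ are hyperbolic. For the separating curve the two factors are $y^m-s_1$ and $y^m-s_1^{-1}$.

The group of $\Sigma_1\setminus\gamma$ acts absolutely irreducibly on $E^2$, because on each pair of pants no product of one eigenvalue from each boundary equals $1$. Its $F$-span contains the scalar $u+u^{-1}$, since $Y+Y^{-1}=\operatorname{tr}Y$ in $\mathrm{SL}_2(E)$. This scalar has $m$ distinct conjugates over $F$, so it generates $E$. The span is therefore $M_2(E)$, whose centralizer in $M_2(D)$ is $E$. An element of $E$ that also commutes with $\operatorname{diag}(v,v^{-1})$ lies in $F$.

*Case B.* We use bending, as in [JM]. Start with a Fuchsian representation into $\mathrm{SO}(2,1)\subset\mathrm{SU}(n-1,1)$. It acts on a three-dimensional subspace $W$, and trivially on $W^\perp$. Choose a nonseparating $\gamma\in P$ and a unit vector $e\in W$ fixed by its holonomy. Twist along $\gamma$ by an element $U\in\mathrm{SU}(\mathbb Ce\oplus W^\perp)$ having $e$ as a cyclic vector.

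Let $Z$ commute with the resulting representation. The group of $\Sigma\setminus\gamma$ is irreducible on $W$, so $Z$ is a scalar $c$ on $W$ and preserves $W^\perp$. Hence $Z$ commutes with the original representation, and therefore with $U$. Then $Z-c$ kills every $U^ke$, so $Z=c$. ∎

**Proposition 6.** *Let $\varphi\in\Gamma_0$, and let $P$ contain a separating curve. There is a pants decomposition $Q$ such that $\operatorname{tr}_\beta\circ\varphi$ is $T^P$-invariant for every loop $\beta$ in a pair of pants of $Q$.*

*Proof.* **Choosing a point.** For $f\in\mathbb C[X]$, expand on $\widetilde X^P$:
$$f(z\cdot x)=\sum_\mu f_\mu(x)z^\mu .$$
Call $\mu$ a *weight* of $f$ if $f_\mu\not\equiv0$. The set of weights is $S_n^P$-invariant.

For a cocharacter $w$ of $T^P$ and $k\in\mathbb Z$, put $f_{w,k}=\sum_{\langle\mu,w\rangle=k}f_\mu$. The nonzero $f_\mu$ are linearly independent. So $f_{w,k}\not\equiv0$ whenever some weight satisfies $\langle\mu,w\rangle=k$.

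Fix $\mathbf H_{\bar F}\cong\mathrm{SL}_n$. Lemma 5 gives a smooth $F$-point on an $F$-form of the irreducible variety $R$. Its neighbourhood is an $F$-analytic manifold in which proper algebraic subsets are nowhere dense. By Baire's theorem there is a nearby $\rho_1:\pi\to\mathbf H(F)$, hyperbolic along $P$, whose character $x_1$ satisfies:

- $x_1\in X^P$ and $\varphi(x_1)\in X^{\rm irr}$;
- none of the countably many nonzero functions $f_{w,k}$, with $f=\operatorname{tr}_\beta\circ\varphi$ and $\beta\in\pi$, vanishes at a lift of $x_1$.

The second condition uses the irreducibility of $\widetilde X^P$.

Twist $\rho_1$ along each $\gamma\in P$ by a nontrivial $F$-cocharacter commuting with $\rho_1(\gamma)$. This gives $\rho_t:\pi\to\mathbf H(F[t^{\pm1}])$. Its character is $x_t=w(t)\cdot x_1$, where every component $w_\gamma$ of $w$ is nonzero.

**Transporting the rank-one form.** Put $L=F((t))$. We claim that $\varphi(x_t)$ is the character of a representation into an $L$-form of $\mathrm{SL}_n$ of rank at most one. Both $x_t$ and $\varphi(x_t)$ are absolutely irreducible, since this holds at $t=1$.

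In Case A, $\mathcal A_{x_t}=M_2(D((t)))$. Since $\varphi^*\alpha=\alpha$, the algebra $\mathcal A_{\varphi(x_t)}$ has the same Brauer class and degree, so the two algebras are isomorphic. The tautological representation at $\varphi(x_t)$ therefore takes values in $\mathrm{SL}_2(D((t)))$. This group has rank one, because $D((t))$ is a division algebra.

In Case B, Tsen's theorem realizes $\varphi(x_t)$ by a representation over $\mathbb C(t)$. Its character is real, so it is isomorphic to its conjugate dual. It therefore preserves a nondegenerate Hermitian form, which we diagonalize with entries in $\mathbb R(t)$. For small real $t>0$ the unordered signature is $\{n-1,1\}$, because $\varphi\in\Gamma_0$. The form has the same signature for the ordering of $\mathbb R((t))$ with $t>0$. Its Witt index over $\mathbb C((t))$ is thus at most one, and this index is the rank of its special unitary group.

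**Conclusion.** Fact 3 gives $Q$ such that $f(x_t)$ has no pole at $t=0$ whenever $f=\operatorname{tr}_\beta\circ\varphi$ with $\beta$ in a pair of pants of $Q$. Since
$$f(x_t)=\sum_kf_{w,k}(x_1)t^k,$$
the choice of $x_1$ shows that $\langle\mu,w\rangle\ge0$ for every weight $\mu$ of $f$.

Each $S_n^P$-orbit of weights sums to zero, so all these pairings vanish. The $S_n^P$-translates of $w$ span the rational cocharacter space, because every $w_\gamma\neq0$. Hence the only possible weight is $0$. ∎

**Proposition 7.** *For $\varphi\in\Gamma_0$ there is $h\in M$ with $\varphi_*\mathfrak a_\gamma=\mathfrak a_{h\gamma}$ for every curve $\gamma$.*

*Proof.* Take $P$ and $Q$ as in Proposition 6. For general $x$, Lemma 3 shows that $\varphi$ maps $T^P\cdot x$ into $T^Q\cdot\varphi(x)$. This is an injective morphism between tori of the same dimension, so $d\varphi$ maps $\mathfrak a_P(x)$ onto $\mathfrak a_Q(\varphi x)$.

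In local flat frames, the matrix of this map is continuous and rational, hence locally constant. So $d\varphi$ is an isomorphism of local systems. By $(*)$, it sends each $\mathfrak a_\gamma$ with $\gamma\in P$ to some $\mathfrak a_\delta$ with $\delta\in Q$.

Any two disjoint curves lie in a pants decomposition containing a separating curve. To see this, assume both are nonseparating. If $g\ge3$, their complement contains a one-holed torus, whose boundary separates. If $g=2$, they lie in two complementary handles.

By Lemma 4 we obtain a well-defined map on curves that preserves disjointness. Its inverse comes from $\varphi^{-1}\in\Gamma_0$. Now apply Fact 4. ∎

## 5. Isomorphisms that fix every curve

For a polynomial $f$, put $q(Y)=\exp\big(f(Y)-\tfrac1n\operatorname{tr}f(Y)\,I\big)$. A *move* on $G^2$ is a map
$$(A,B)\mapsto(Aq(B),B)\qquad\text{or}\qquad(A,B)\mapsto(A,Bq(A)).$$
Moves are holomorphic, commute with conjugation, and preserve $C=[A,B]$. If $Y$ has distinct eigenvalues, the elements $q(Y)$ exhaust its centralizer in $G$. So on a handle $(\rho(a_i),\rho(b_i))$, the moves are the twists along $b_i$ and $a_i$.

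**Lemma 8.** *Let $V$ be the span of the first entries of all pairs obtained from $(A,B)$ by sequences of moves. Outside a proper analytic subset of $G^2$, the orthogonal complement of $V$ for the trace pairing is $\mathbb C\,(C^{-1}-I)$.*

*Proof.* Since $C^{-1}A=BAB^{-1}$, we have $\operatorname{tr}((C^{-1}-I)A)=0$. This persists under moves. By holomorphy, it remains to find one pair with $\dim V\ge n^2-1$.

Take $A$ proportional to $\operatorname{diag}(1,\xi,\dots,\xi^{n-1})$, with $\xi$ a primitive $n$-th root of unity, and $B$ proportional to the cyclic shift. Each normalizes the centralizer torus of the other. Conjugating the pair by an element of either torus is therefore a move.

The two tori generate $G$. Indeed, the Lie algebra they generate contains the traceless diagonal matrices and $B$. It thus contains the root vectors $E_{i+1,i}$ for $i\in\mathbb Z/n$, which generate $\mathfrak{sl}_n$. So $V$ contains the conjugacy class of $A$, which spans $\mathfrak{sl}_n$. ∎

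The next lemma is the generic case of results of Hartfiel and Loewy [HL].

**Lemma 9.** *If $B$ is general and $B'$ has the same principal minors, then $B'$ is diagonally conjugate to $B$ or to $B^\top$.*

*Proof.* Put $u_{ij}=B'_{ij}/B_{ij}$ and $v_{ij}=B_{ji}/B_{ij}$. The minors of sizes one and two give $u_{ii}=1$ and $u_{ij}u_{ji}=1$. So $u$ and $v$ are multiplicative $1$-cochains on the simplex with $n$ vertices.

The minors of size at most three determine the sum and product of $B_{ij}B_{jk}B_{ki}$ and $B_{ji}B_{kj}B_{ik}$. Thus on each triangle, either $du=1$ or $du=dv$.

For general $B$, the product of $dv$ over a nonempty proper set of oriented faces of a tetrahedron is not $1$. Since $ddu=1$, the same alternative holds on all four faces, and hence on all triangles. So $u$ or $u/v$ is a coboundary. ∎

**Proposition 10.** *Let $n\ge3$. An isomorphism $\varphi:X_\zeta\to X_{\zeta'}$ with $\varphi_*\mathfrak a_\gamma=\mathfrak a_\gamma$ for all $\gamma$ is standard.*

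*Proof.* Write $x=[\rho]$ and $\varphi(x)=[\rho']$. Put $A_i=\rho(a_i)$ and $B_i=\rho(b_i)$, and use primes for $\rho'$. We omit the index when $i=1$.

**Step 1: eigenvalues.** In an eigenbasis of $A$, twisting along $a$ gives
$$\operatorname{tr}_b(z\cdot x)=\sum_i z_iB_{ii}.$$
So general $T_a$-orbits are free, and $\varphi(z\cdot x)=\ell(z)\cdot\varphi(x)$ for some $\ell\in\operatorname{Aut}(T)$.

The map $\ell$ intertwines the monodromies, so it normalizes $S_n$. It therefore preserves the invariant quadratic form on the root lattice, and lies in $\{\pm1\}\times S_n$. Given an ordering $\lambda$ of the eigenvalues of $A$, there is thus a unique ordering $\lambda'$ of those of $A'$ for which $\ell(z)=z^\varepsilon$ with $\varepsilon=\pm1$.

The Dehn twist $\tau_a:(A,B)\mapsto(A,BA)$ acts by $x\mapsto\lambda\cdot x$. Hence $\psi=\tau_a^{-1}\varphi^{-1}\tau_a\varphi$ acts by $x\mapsto\theta\cdot x$, where $\theta=(\lambda')^\varepsilon\lambda^{-1}$ is constant on each orbit. Monodromy permutes the $\theta_i$ through all of $S_n$. So they are either all equal or generically pairwise distinct.

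Suppose they are distinct. The map $\psi$ preserves $\mathfrak a_b$, so each local section $\partial$ of $\mathfrak a_b$ annihilates $\operatorname{tr}_b\circ\psi^k=\sum\theta_i^kB_{ii}$. That is,
$$\sum_i\theta_i^k\big(\partial B_{ii}+kB_{ii}\,\partial\log\theta_i\big)=0\qquad\text{for all }k\ge0 .$$
The sequences $\theta_i^k$ and $k\theta_i^k$ are linearly independent, so $\partial B_{ii}=0$. By Fact 1, the rational function $\Delta(A,B)=\prod_iB_{ii}$ on $G^2$ is then invariant under $(A,B)\mapsto(AB,B)$.

The function $\Delta$ is regular wherever $A$ has distinct eigenvalues. Take $A=A_0\oplus N$ and $B=B_0\oplus I$, with $A_0,B_0\in\mathrm{SL}_2$ general and $N$ diagonal with distinct entries. Direct computation gives
$$\Delta=1-\frac{\operatorname{tr}[A_0,B_0]-2}{(\operatorname{tr}A_0)^2-4}.$$
Replacing $A_0$ by $A_0B_0$ fixes the numerator and changes the denominator. This is a contradiction.

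So $\theta$ is a constant $c\in\mu_n$. Thus $\lambda'=(c\lambda)^\varepsilon$, and $\psi$ is multiplication by a character.

This argument applies to every nonseparating curve. Hence $\varphi$ commutes, up to characters, with all Dehn twists about such curves. These twists generate a group that is transitive on nonseparating curves, so $\varepsilon$ does not depend on the curve.

Compose $\varphi$ with duality, if necessary, to make $\varepsilon=1$. Then compose with a character to make $c=1$ for all $a_i$ and $b_i$. We now have:

1. $\varphi$ preserves the characteristic polynomials of all $A_i$ and $B_i$, and commutes with the moves on each handle.
2. For each nonseparating simple loop $\beta$, there is a constant $c_\beta\in\mu_n$ with $\operatorname{tr}_\beta\circ\varphi=c_\beta\operatorname{tr}_\beta$.

**Step 2: one handle.** For general $x$, conjugate so that $A'=A$ is diagonal. By (1), $B'z$ and $Bz$ have the same characteristic polynomial for every $z\in T$. Comparing coefficients in $z$ shows that $B'$ and $B$ have the same principal minors.

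By Lemma 9, $(A',B')$ is conjugate to $(A,B)$ or to $(A^\top,B^\top)$. At the level of characters both conditions are closed, so one of them holds throughout the irreducible variety $X_\zeta$. Call these the *direct* and *transposed* cases.

Put $\hat A=AC^{-1}$ and $\hat B=CB$. The pair $(\hat A,\hat B)$ is the conjugate of $(A,B)$ by $AB$. For general $x$ we can therefore normalize $\rho'$ so that
$$(A',B')=(A,B)\qquad\text{or}\qquad(A',B')=(\hat A^\top,\hat B^\top).$$

Either equation persists when the same move is applied to $(A,B)$ and $(A',B')$. In the transposed case, this follows from $\hat B=ABA^{-1}$ and $\hat A=\hat BA\hat B^{-1}$. These identities show that the two moves act by $\hat A\mapsto q(\hat B)\hat A$ and $\hat B\mapsto q(\hat A)\hat B$.

**Step 3: the other handles.** Take $x$ general, so that Lemma 8 applies and $C^{-1}-I$ is invertible. Fix $j\ge2$. The loop $a_1a_j$ is simple and nonseparating, being a band sum of $a_1$ and $a_j$. Put $c_j=c_{a_1a_j}$.

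Let $\Pi_k$ and $\Pi'_k$ be corresponding eigenprojectors of $B_j$ and $B_j'$. Apply arbitrary moves to the first handle, replacing $A,A'$ by $U,U'$. Also apply the move $A_j\mapsto A_jq(B_j)$. Properties (1) and (2) give
$$\operatorname{tr}\big(U'A'_j\,q(B_j')\big)=c_j\operatorname{tr}\big(UA_j\,q(B_j)\big).$$
Since $T$ spans the diagonal matrices, it follows that for every $k$,
$$\operatorname{tr}(U'A_j'\Pi_k')=c_j\operatorname{tr}(UA_j\Pi_k).$$

In the direct case $U'=U$. By Lemma 8, the matrix $A_j'\Pi'_k-c_jA_j\Pi_k$ is a multiple of $C^{-1}-I$. Its rank is at most $2<n$, so it is zero. Summing over $k$ gives $A_j'=c_jA_j$. Then $\Pi_k'=\Pi_k$, so $B'_j=B_j$. Thus $\varphi$ is multiplication by a fixed character on a dense set, and hence everywhere.

In the transposed case $U'=(UC^{-1})^\top$. The same rank argument gives $C^{-1}(A_j'\Pi_k')^\top=c_jA_j\Pi_k$, and hence $(A_j')^\top=c_jCA_j$. Taking traces and using (1),
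$$\operatorname{tr}A_2=c_2\operatorname{tr}(CA_2)\quad\text{on }R_\zeta .$$
If $g\ge3$, Fact 1 lets $C$ and $A_2$ vary independently over $G$, so this is impossible.

If $g=2$, the hyperelliptic involution fixes every curve. In $\pi_1\Sigma$ it sends each pair $(a_i,b_i)$ to a conjugate of $(a_i^{-1},b_i^{-1})$. Combined with duality and a suitable character, it gives a standard isomorphism that preserves every $\mathfrak a_\gamma$ and transposes both handles. Composing $\varphi$ with this isomorphism reduces us to the direct case. ∎

## 6. Proofs of the main results

*Proof of Theorems A and B.* For Theorem B, note that the unitary locus is Zariski dense, since near an irreducible unitary character it is the whole real locus. If $\varphi$ maps this locus into itself, then $\varphi$ and $\sigma\varphi\sigma$ agree on it, and hence everywhere. So $\varphi$ lies in the group $\Gamma$ of Case B. In that case put $\zeta=\zeta'=1$.

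Propositions 7 and 10 give $\Gamma_0\subset\mathrm{Std}_\zeta$. So $\mathrm{Std}_\zeta$ has finite index in $\Gamma$, and the same holds for $\zeta'$.

Let $\varphi:X_\zeta\to X_{\zeta'}$ be the given isomorphism. Conjugation by $\varphi$ identifies the two groups $\Gamma$. It therefore identifies finite-index subgroups $\Lambda\subset\mathrm{Std}_\zeta$ and $\Lambda'\subset\mathrm{Std}_{\zeta'}$.

A finite-index subgroup of $M$ has no nontrivial finite normal subgroup. Indeed, an element of such a normal subgroup commutes with a power of every Dehn twist, and so fixes every curve. The kernels of $\Lambda\to M$ and $\Lambda'\to M$ are thus the largest finite normal subgroups of $\Lambda$ and $\Lambda'$.

Consequently $\varphi$ induces an isomorphism between finite-index subgroups of $M$. By Fact 4, after composing $\varphi$ with a standard automorphism, we may assume this isomorphism is the identity.

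Let $\gamma$ be a curve. For some $N>0$, the elements $\varphi\tau_\gamma^N\varphi^{-1}$ and $\tau_\gamma^N$ of $\mathrm{Std}_{\zeta'}$ have the same image in $M$. The kernel is finite, so after replacing $N$ by a multiple,
$$\varphi\,\tau_\gamma^N=\tau_\gamma^N\varphi .$$

By Lemma 2, for $x$ outside countably many proper subvarieties, the $N$-th power of the eigenvalue tuple of $\gamma$ generates a Zariski dense subgroup of $T$. The same holds at $\varphi(x)$. The Zariski closures of the two $\tau_\gamma^N$-orbits are then $T_\gamma\cdot x$ and $T_\gamma\cdot\varphi(x)$, so $\varphi$ maps the first onto the second.

By density, $d\varphi$ preserves the complex span of $\mathfrak a_\gamma$. Hence $\varphi_*\mathfrak a_\gamma=\mathfrak a_\gamma$ for every $\gamma$, and Proposition 10 shows that $\varphi$ is standard. ∎

*Proof of Corollary C.* Standard isomorphisms send $\zeta$ to $\zeta^{\pm1}$, and duality realizes $\zeta^{-1}$. This proves (2).

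Standard automorphisms of $X_1$ preserve the unitary locus. It remains to check that the group in (1) acts faithfully when $n\ge3$. If an element acts trivially, Lemma 4 shows that its mapping class is central. Up to scalars and conjugation, it then sends $(A,B)$ to one of
$$(A,B),\qquad(A^{-1},B^{-1}),\qquad\big((A^\top)^{-1},(B^\top)^{-1}\big),\qquad(A^\top,B^\top).$$
The eigenvalues of a general $A$ exclude the middle two. The last inverts the eigenvalues of $[A,B]$, so it is also excluded. The element is therefore a character. It is trivial, because the traces of the generators do not vanish identically. ∎
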